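\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\Q}}\newcommand{\cD}{\mathcal D}\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Elliptic curves over number fields and $\ell$-adic images of Galois}
\author{Claude}
\date{Autonomous unpublished manuscript}

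\begin{abstract}
We show that the $2$-adic image of Galois of a non-CM elliptic curve over a number field of degree at most $d$ has index at most $(2d)^A$, apart from at most one geometric isogeny class and its conjugates. Here $A$ is an effective absolute constant. The same holds for every prime $\ell$, with the bound $(\ell d)^A$. For a set of degrees of density one there is no exception at all.
\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be an elliptic curve without complex multiplication over a number field $K$, and let $\ell$ be a prime. By Serre's open image theorem \cite{Ser}, the index
\[ i_\ell(E/K)=[\GL_2(\Z_\ell):\rho_{E,\ell^\infty}(G_K)] \]
is finite, and Mazur's Program B asks which images occur as $E$ varies. Rouse and Zureick-Brown \cite{RZB} answered this for $K=\Q$ and $\ell=2$. Apart from eight $j$-invariants, the image always comes from a modular curve with infinitely many rational points. They deduce that the index is at most $96$ and that $1208$ images occur. The classification over $\Q$ is now complete for several other primes \cite{RSZB,BBHJM,Ngu}.

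Much less is known over other fields. Arai \cite{Ara} bounded the index in terms of $\ell$ and $K$. By Cadoret and Tamagawa \cite{CT}, its supremum $N_\ell(d)$ over all non-CM curves and all fields of degree $d$ is finite. Both proofs rest on Faltings' theorems and are ineffective. Gonality estimates \cite{Abr} give a bound linear in $d$ outside a finite set of $j$-invariants, but say nothing about the index on that set. Lombardo's bound \cite{Lom} is effective, but grows with the height of $E$. The basic difficulty is the tower of non-split Cartan curves, in which CM points of bounded degree persist at every level.

\subsection*{Main theorem}
We prove a trichotomy like that of \cite[Theorem 1.1]{RZB} for all number fields and all primes. The bound is polynomial, and a single isogeny class takes the place of the table of exceptions.

\begin{theorem}\label{T:main}
There is an effectively computable absolute constant $A$ with the following property. For every prime $\ell$ and every $d\ge1$ there is an elliptic curve $E_{\ell,d}/\Qbar$ such that each elliptic curve $E$ over a number field $K$ of degree at most $d$ satisfies one of the following:
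\begin{itemize}
\item $i_\ell(E/K)\le(\ell d)^A$.
\item $E$ is a CM curve.
\item $E$ is isogenous over $\Qbar$ to a Galois conjugate of $E_{\ell,d}$.
\end{itemize}
\end{theorem}

Parts (2) and (3) of the next statement admit no exceptional curves.

\begin{corollary}\label{C:main}
The constant $A$ can be chosen so that the following hold for every $\ell$.
\begin{enumerate}
\item There is a finite or infinite sequence of curves $E_i/\Qbar$, with positive integers $\delta_i$ satisfying $\delta_{i+1}>\ell\delta_i^2$, as follows. Any non-CM $E/K$ with $i_\ell(E/K)>(\ell[K:\Q])^A$ is isogenous over $\Qbar$ to a conjugate of some $E_i$, and $\delta_i$ divides $[K:\Q]$.
\item We have $N_\ell(d)\le(\ell d)^A$ for all $d$ outside a set of density zero, and for all but $O_\ell(\log\log x)$ of the primes $d\le x$.
\item Up to conjugacy in $\GL_2(\Q_\ell)$, at most $(2d)^{A_\ell}$ groups occur as $\ell$-adic images of non-CM curves over fields of degree at most $d$. Here $A_\ell$ is effective and depends only on $\ell$.
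\end{enumerate}
\end{corollary}

\begin{remark}[What is not proved]
Some power of $d$ is necessary. Indeed, if a curve over $\Q$ has surjective $\ell$-adic representation, then over the field of a cyclic $\ell^n$-isogeny its index equals the degree. We do not compute $A$, and over $\Q$ the result of \cite{RZB} is far more precise. We expect that the third alternative can be deleted, but we cannot prove this. As in the theorems of Landau and Tatuzawa on exceptional characters, our argument plays one exception against another.
\end{remark}

\begin{remark}[Related work]
To our knowledge, no explicit rate of growth for $N_\ell(d)$ had been proved along any infinite set of degrees. Turcas \cite{Tur} derives an ineffective uniform bound on the adelic index from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{Tur} an announcement by Alp\"oge and a collaborator, released without proofs, of Vojta's conjecture and of a bound $Cd^4$ for the exceptional primes in Serre's question. Nothing here depends on that announcement.
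\end{remark}

The proof has four steps.
\begin{enumerate}
\item (Sections \ref{S:curves} and \ref{S:groups}.) A curve of large index gives a rational divisor of degree at most $2d$ on a modular curve whose genus is polynomial in $\ell d$.
\item (Section \ref{S:rank}.) The Jacobians of all these modular curves share a factor of large dimension whose rank over its endomorphism field is at most one.
\item (Sections \ref{S:corr} and \ref{S:heights}.) Non-isogenous points of large height are nearly orthogonal, even after any homomorphism of Jacobians is applied to one of them.
\item (Section \ref{S:proof}.) Two exceptional classes would therefore give independent points on the common factor.
\end{enumerate}
Step (3) is a form of the inequalities of Mumford \cite{Mum} and Vojta \cite{Voj}; for Vojta's inequality with polynomial constants see \cite{YYZ}. Comparing independence of points with a rank bound is the method of Dem'janenko and Manin \cite{Man}. Summing over conjugates to obtain uniformity in the field follows Kamienny \cite{Kam}.

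\section{The modular curves $X_U$}\label{S:curves}

Implied constants without a subscript are absolute and effective. Put $P=\PGL_2(\Q_\ell)$ and $P_0=\PGL_2(\Z_\ell)$, let $P_n\subset P_0$ be the kernel of reduction modulo $\ell^n$, and normalize Haar measure by $\vol(P_0)=1$. A compact subgroup $U\subset P$ preserves a vertex or an edge of the tree of homothety classes of lattices. Call $U$ \emph{standard} if it preserves the class of $\Z_\ell^2$ or an edge containing that class. Then $U^0=U\cap P_0$ has index at most $2$ in $U$.

For $U\subset P_0$ open, let $X_U/\Q$ be the coarse modular curve attached to the preimage of $U$ in $\GL_2(\Z_\ell)$, and let $J_U=\operatorname{Pic}^0X_U$. The curve has at most four geometric components, which are Galois conjugate. Each has the form $\Lambda\backslash\mathbb H^*$ for a congruence subgroup $\Lambda\subset\PSL_2(\Z)$ of index at most $[P_0:U]$. For squarefree $M$ prime to $\ell$ there is a Hecke correspondence $T_M$ of degree $\psi(M)=\prod_{p\mid M}(p+1)$, and $T_M\circ T_M$ preserves each component. The normalizer of $U$ in $P$ acts over $\Q$ and commutes with the $T_M$. Eichler--Shimura theory gives an isogeny over $\Q$, compatible with these actions,
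\begin{equation}\label{E:ES}
J_U\sim\prod_fA_f^{\dim\pi_f^U}.
\end{equation}
Here $f$ runs over Galois orbits of weight $2$ newforms of $\ell$-power level and trivial character, and $\pi_f$ is the local component at $\ell$. The field $K_f=\End_\Q(A_f)\otimes\Q$ is totally real of degree $\dim A_f$.

\subsection{Isogeny classes}
Let $E/\Qbar$ be non-CM, and let $\mathcal T_p$ be the tree of lattice classes in $V_pE$. The points of $X_U$ isogenous to $E$ correspond bijectively to pairs $((L_p)_{p\ne\ell},\alpha)$. Here $L_p$ is a vertex of $\mathcal T_p$, equal to $[T_pE]$ for almost all $p$, and $\alpha\colon\Q_\ell^2\to V_\ell E$ is an isomorphism taken modulo scalars and $U$.

Let $W\subset G_\Q$ be the group of $\sigma$ for which $E^\sigma$ is isogenous to $E$. Composing $\sigma$ with an isogeny $E^\sigma\to E$ defines a projective action of $W$ on each $V_pE$, and this gives the Galois action on the pairs above. Let $W^+\subset W$ be the subgroup preserving the two parity classes of vertices in every $\mathcal T_p$, including $p=\ell$. Let $\Gamma_E\subset P$ be the image of $W$, in a basis of $V_\ell E$ which makes it standard. It is compact and open. Put
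\[ \delta(E)=[G_\Q:W^+],\qquad I(E)=1/\vol(\Gamma_E). \]
Call two curves \emph{equivalent} if one is isogenous to a Galois conjugate of the other. Equivalent curves have the same $\delta$ and $I$.

\begin{lemma}\label{L:index}
If $E$ is defined over a field $K$ of degree $d$, then $\delta(E)\mid d$ and
\[ I(E)\le i_\ell(E/K)\le(\ell dI(E))^{O(1)}. \]
\end{lemma}
\begin{proof}
The group $G_K$ fixes each $[T_pE]$, so it lies in $W^+$. Let $G$ be its $\ell$-adic image. The projective image $\overline G$ has index at most $d$ in $\Gamma_E$, so its index in $\PGL(T_\ell E)\cong P_0$ lies between $I(E)$ and $dI(E)$. Take $n$ minimal with $\ell^n\ge dI(E)$. Then $\overline G$ contains all $\ell^n$-th powers in the pro-$\ell$ group $P_2$, and hence contains $P_{n+2}$. So $G$ contains the closed commutator subgroup of $1+\ell^{n+2}M_2(\Z_\ell)$, which contains every matrix of determinant $1$ congruent to $1$ modulo $\ell^{2n+6}$. Finally, $\det G$ has index at most $d$ in $\Z_\ell^\times$.
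\end{proof}

Our results will follow from the next statement, which is proved in Section \ref{S:proof}.

\begin{proposition}\label{P:key}
There is an effective absolute constant $A_0$ such that any two non-CM curves with $\delta\le d$ and $I>(\ell d)^{A_0}$ are equivalent.
\end{proposition}

We choose points in an isogeny class by the argument of Elkies \cite{Elk}.

\begin{lemma}\label{L:D}
Let $U\supset\Gamma_E$ be a standard compact subgroup. There is an orbit $\cD\subset X_{U^0}(\Qbar)$ of $G_\Q\times U/U^0$, consisting of at most $2\delta(E)$ points equivalent to $E$, with the following property. For some group $B$ of squarefree integers prime to $\ell$ (multiplied modulo squares) with $\#B\le\delta(E)$, and for each $x\in\cD$, the points of $\cD$ isogenous to $x$ can be indexed bijectively as
\[ x_{M,u}\in uT_M(x),\qquad (M,u)\in B\times U/U^0. \]
\end{lemma}
\begin{proof}
For $p\ne\ell$, the group $W$ has a finite orbit on $\mathcal T_p$, so it preserves a vertex or an edge. For almost all $p$ it fixes $[T_pE]$, and we take this for $L_p$. For the other $p$, let $L_p$ be a fixed vertex if there is one, and otherwise an endpoint of a preserved edge. For $\sigma\in W$ let $M(\sigma)$ be the product of the $p\neq\ell$ with $\sigma L_p\ne L_p$. Then $M$ is a homomorphism which is trivial on $W^+$. Let $B$ be its image.

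Let $x=((L_p),\alpha)$, where $\alpha$ is the chosen basis, and let $\cD$ be its orbit. Since $W^+$ fixes $x$, we have $\#\cD\le2\delta(E)$. Since $\Gamma_E\subset U$, the points of $\cD$ isogenous to $x$ are the $((\sigma L_p),\alpha u)$ with $\sigma\in W$ and $u\in U/U^0$. This proves the claim for $x$, and it follows for the other points by transitivity.
\end{proof}

\section{Subgroups of $\PGL_2(\Q_\ell)$}\label{S:groups}

Let $U\subset P$ be compact and open, and let $\xi\in\mathbb P^1(\Q_\ell)$. The \emph{ratio} of an element of $U$ fixing $\xi$ is its eigenvalue on $\xi$ divided by its other eigenvalue. The ratios form a closed subgroup $R_\xi(U)\subset\Z_\ell^\times$.

\begin{lemma}\label{L:ratio}
If $m\ge2$ and $R_\xi(U)\supset1+\ell^m\Z_\ell$ for every $\xi$, then $\vol(U)\ge\ell^{-O(m)}$.
\end{lemma}
\begin{proof}
We may assume $U$ is standard. Then $U_2=U\cap P_2$ has index $\ell^{O(1)}$ in $U$. Taking powers, we find for each $\xi$ an element $u_\xi\in U_2$ fixing $\xi$ whose ratio $t_\xi$ satisfies $\ord_\ell(t_\xi-1)=m+O(1)$. Let $\mathfrak l$ be the $\Z_\ell$-span of $\log U_2$. It is a lattice in $\mathfrak g_0=M_2(\Z_\ell)/\Z_\ell$, stable under conjugation by $U_2$.

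Choose a basis of $\Q_\ell^2$ in which $u=u_\infty$ is $\operatorname{diag}(t,1)$. In this basis write the elements of $\mathfrak l$ as $\left(\begin{smallmatrix}a&b\\c&0\end{smallmatrix}\right)$. The measure $da\,db\,dc$ is invariant under conjugation, so it gives $\mathfrak g_0$ volume $1$. Let $\beta$ and $\gamma$ be the least valuations of $b$ and $c$ on $\mathfrak l$. The operators $(\operatorname{Ad}u-1)(\operatorname{Ad}u-t^{\mp1})$ isolate these two entries and raise their valuations by $2m+O(1)$. Since also $\log u\in\mathfrak l$, we get
\[ [\mathfrak g_0:\mathfrak l]\le\ell^{\beta+\gamma+5m+O(1)}. \]
If $\left(\begin{smallmatrix}a&b\\c&0\end{smallmatrix}\right)$ preserves the line $\xi=(z:1)$, its eigenvalues differ by $cz+b/z$. Apply this to $\log u_\xi$ with $\ord_\ell z=\lfloor(\beta-\gamma)/2\rfloor$. It gives $\beta+\gamma\le2m+O(1)$, so $[\mathfrak g_0:\mathfrak l]=\ell^\nu$ with $\nu=O(m)$.

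Choose a basis $x_1,x_2,x_3$ of $\mathfrak l$ inside $\log U_2$. The map $\Z_\ell^3\to U_2$ sending $(n_i)$ to $\prod\exp(n_ix_i)$ is given by integral power series, and its Jacobian determinant at $0$ has valuation $\nu$. By Hensel's lemma its image contains $P_{2\nu+1}$.
\end{proof}

Let $\mathcal X_m$ be the set of even primitive characters modulo $\ell^m$ of $\ell$-power order.

\begin{corollary}\label{C:U}
There is an absolute constant $c$ with the following property. If $m\ge10$, every standard compact group $\Gamma$ with $\vol(\Gamma)\le\ell^{-cm}$ lies in a standard compact group $U$ such that
\begin{enumerate}
\item $\vol(U)\ge\ell^{-O(m)}$, and
\item the principal series $\pi(\chi,\chi^{-1})$ has a nonzero $U$-fixed vector whenever $\chi|_{\Z_\ell^\times}\in\mathcal X_m$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $Q_n$ be the group fixing all vertices within distance $n$ of the vertex or edge preserved by $\Gamma$. The groups $\Gamma Q_n$ decrease to $\Gamma$, with successive indices $\ell^{O(1)}$. Let $U$ be the first of volume at most $\ell^{-cm}$. Then (1) holds. For large $c$, Lemma \ref{L:ratio} gives a $\xi$ with $R_\xi(U)\not\supset1+\ell^m\Z_\ell$. Every element of $R_\xi(U)$ is then congruent to a root of unity of $\Z_\ell$ modulo $\ell^m$, so $\chi$ is trivial on $R_\xi(U)$. The induced representation therefore contains a $U$-invariant function supported over the orbit of $\xi$.
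\end{proof}

\section{A common factor of rank at most one}\label{S:rank}

\begin{proposition}\label{P:f}
For $m\ge10$ there is a weight $2$ newform $f$ of $\ell$-power level and trivial character such that
\begin{enumerate}
\item $\pi_f=\pi(\chi,\chi^{-1})$ with $\chi|_{\Z_\ell^\times}\in\mathcal X_m$,
\item $\dim A_f\ge\ell^{m-4}$, and
\item $A_f(\Q)\otimes\Q$ has dimension at most $1$ over $K_f$.
\end{enumerate}
\end{proposition}
\begin{proof}
We change the character modulo $\ell$, as in Carayol's lemma \cite{Car}. Take $\mu\in\mathcal X_m$. The conductor of $\mu^2$ is $\ell^r$ with $r\in\{m-1,m\}$. Let $\mathcal O=\Z_\ell[\mu]$, with uniformizer $\lambda$ and residue field $\F_\ell$. The group $\Lambda=\Gamma_0(\ell^r)/\{\pm1\}$ is a free product of cyclic groups and has no $\ell$-torsion. Hence for $\theta\in\{1,\mu^2\}$ there is a Hecke-equivariant isomorphism
\[ H^1(\Lambda,\mathcal O(\theta))/\lambda\cong H^1(\Lambda,\F_\ell). \]
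The torsion of $H^1(\Lambda,\mathcal O(\theta))$ is cyclic, since its $\lambda$-torsion is a quotient of $H^0(\Lambda,\F_\ell)$.

Localize at the ideal generated by $\lambda$ and the $T_p-1-p$ for $p\ne\ell$. The two localized modules have ranks differing by at most $1$. For $\theta=1$ the rank is at least $r$, because of the Eisenstein series $E_2(z)-\ell^iE_2(\ell^iz)$ with $1\le i\le r$. For the primitive character $\theta=\mu^2$, the Eisenstein space has dimension $2<r-1$. So there is a newform of level $\ell^r$ and character $\mu^2$ with $a_p\equiv1+p$ modulo a prime above $\ell$, for all $p\ne\ell$. Its component at $\ell$ is a principal series with one unramified character. Let $f$ be its twist by $\mu^{-1}$. Then (1) holds, and $f$ satisfies the same congruences. The pair $\{\mu,\mu^{-1}\}$ is determined by $\pi_f$ and has at least $\ell^{m-4}$ Galois conjugates, which gives (2).

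Let $V$ be the two-dimensional Tate module of $A_f$ at the prime of congruence. Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $\{\ell,\infty\}$. The residual constituents of $V$ are the trivial and cyclotomic characters. For odd $\ell$, the dimensions $(h^0,h^1)$ of $G_S$-cohomology are $(1,1)$ for $\F_\ell$ and $(0,1)$ for $\F_\ell(1)$. Tate's global Euler characteristic formula gives $h^2=0$ in both cases. For $\ell=2$ we work over $\Q(i)$, where $\F_2$ has $(h^0,h^1)=(1,2)$, and again $h^2=0$. By d\'evissage, and restriction to $\Q(i)$ if $\ell=2$, we get $H^2(G_S,V)=0$. As $V$ is odd and has no invariants, Tate's formula now gives $\dim H^1(G_S,V)=1$. The Kummer map gives (3).
\end{proof}

\section{Correspondences of small degree}\label{S:corr}

Let $X,X'$ be curves over $\Qbar$ of genera $g,g'\ge2$, with Jacobians $J,J'$. Give $\Hom(J,J')_\R$ the inner product $(S,T)=\tr(S^\dagger T\mid H_1(J))$, where $\dagger$ is the adjoint for the polarizations. An irreducible curve $C\subset X\times X'$ has degrees $a_C$ over $X$ and $b_C$ over $X'$, and induces $[C]\in\Hom(J,J')$. Let $F$ and $F'$ be the classes of $\{\mathrm{pt}\}\times X'$ and $X\times\{\mathrm{pt}\}$. There is a linear map $T\mapsto\cP_T$ to real N\'eron--Severi classes with
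\[ \cP_{[C]}=b_CF+a_CF'-C,\qquad\cP_T\cdot C=(T,[C]),\qquad\cP_T^2=-\|T\|^2. \]
If $C$ is not a fibre, then $2p_a(C)-2\ge(2g-2)a_C$, so adjunction gives
\begin{equation}\label{E:adj}
\|[C]\|^2=2a_Cb_C-C^2\le2a_Cb_C+(2g'-2)b_C.
\end{equation}
If $X$ and $X'$ are modular curves, call $C$ \emph{modular} if it is the closure of the image of $\{(\tau,\alpha\tau):\tau\in\mathbb H\}$ for some $\alpha\in\GL_2^+(\Q)$. Two distinct modular correspondences meet only at cusps and CM points.

The next proof combines Hecke commutation with gonality, as is done for automorphisms in \cite{DLM}.

\begin{lemma}\label{L:rigid}
There is a number $\kappa=\ell^{O(1)}$, with $\kappa\ge1$, as follows. If $X$ and $X'$ are geometric components of $X_U$ and $X_{U'}$, then every irreducible $C\subset X\times X'$ which is not a fibre and has $a_C<g'/\kappa$ is modular.
\end{lemma}
\begin{proof}
Let $q=7$ if $\ell=2$, and otherwise let $q$ be the least quadratic non-residue modulo $\ell$. Then $q$ is inert in every imaginary quadratic field unramified outside $\ell$. Put $Z=T_q\circ T_q$.

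We claim that $Z$ commutes with every $\Qbar$-homomorphism $J_U\to J_{U'}$. Such a map commutes with an open subgroup of $G_\Q$. The representation of a non-CM newform is irreducible on every open subgroup \cite{Rib}. So if the map links the eigenspaces of $f$ and $f'$, then either both forms have CM, or $f'$ is a twist of $f$. In the first case $a_q(f)=a_q(f')=0$. In the second the twist is at most quadratic, by comparing determinants. Thus $a_q(f)^2=a_q(f')^2$, which proves the claim.

For $x,x'\in X$, the effective divisors $ZC(x)+CZ(x')$ and $CZ(x)+ZC(x')$ are therefore linearly equivalent. They have degree $2(q+1)^2a_C$. By \cite{Abr}, the gonality of $X'$ is at least $7/800$ times its index, and hence is $\gg g'$. For suitable $\kappa$ the two divisors must then be equal. Choosing $x'$ generally gives $ZC(x)=CZ(x)$ for every $x$.

Hence $C(Z^n(x))=Z^n(C(x))$ for all $n$. So the image of $C$ in the $(j,j')$-plane contains infinitely many points whose coordinates lie in finitely many isogeny classes over $\Qbar$. By \cite[Theorem 3]{HP}, an irreducible plane curve with this property is horizontal, vertical, or some $Y_0(N)$. Therefore $C$ is modular.
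\end{proof}

\section{Analysis of rational points -- theory}\label{S:heights}

A \emph{congruence curve of size $s$} is a curve $X=\Lambda\backslash\mathbb H^*$ over $\Qbar$, of genus $g\ge2$ and with at least two cusps, where $\Lambda\subset\PSL_2(\Z)$ is a congruence subgroup of index at most $s$. We identify $x\in X(\Qbar)$ with $x-o\in J(\Qbar)_\R$, where $o$ is a cusp. By the Manin--Drinfeld theorem the choice of $o$ is immaterial. Let $\langle\,,\rangle$ be the absolute N\'eron--Tate pairing, normalized so that $|x|^2=\langle x,x\rangle$ is the height attached to $2\Theta$. Put
\[ H(x)=|x|^2/2g. \]

\subsection{Admissible metrics}
We work over a sufficiently large number field $k$, and weight sums over its places by $[k_v:\Q_v]/[k:\Q]$. We use Zhang's admissible metrics \cite{Zh1}; see also \cite[Appendix A]{Yua}. At each place there are a probability measure $\mu_v$ and a Green function $\gamma_v(x,y)=\log\|1_x(y)\|_v$ of $\mu_v$-mean zero. The resulting pairing satisfies $(x\cdot y)=-\sum_v\gamma_v(x,y)$ for $x\ne y$, and $(x\cdot x)=-(\omega\cdot x)$, and $(\omega\cdot\omega)\ge0$. On divisors of degree zero it equals $-\langle\,,\rangle$. Canonical metrics on $J$ pull back to admissible metrics on $X$.

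There are numbers $b_v\ge0$, almost all zero, with $\sum_vb_v\le s^{O(1)}$ and the following properties.
\begin{enumerate}
\item[(a)] We have $\gamma_v\le b_v$.
\item[(b)] Each $p\in X(\mathbb C_v)$ is the centre of a coordinate disc $|t|<1$ on which $\bigl|\gamma_v(p,\cdot)-\log|t|\bigr|\le b_v$. For finite $v$ this disc is a smooth formal fibre of a semistable model. For infinite $v$ we have $\mu_v\le i\,dt\wedge d\bar t$ on it.
\end{enumerate}
These follow from the bounds of Javanpeykar \cite{Jav}, since $X$ has Belyi degree at most $s$. At infinite places they are Merkl's theorem applied to the atlas of \cite[\S3]{Jav}, after shrinking the charts by a factor $s^{O(1)}$. At a finite place take the component of $p$ in the complement of the skeleton. The Green function of the reduction graph is bounded by the total length of the graph, and these lengths sum to at most $5\cdot10^8g^2s^5$ by \cite[Theorem 1.1.1]{Jav}.

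\begin{lemma}\label{L:mumford}
For a cusp $o$, points $x\ne y$, and $0<\epsilon\le1$, we have
\begin{gather*}
0\le(\omega\cdot x)\le4gH(x)+s^{O(1)},\qquad|(x\cdot o)-H(x)|\le\epsilon H(x)+s^{O(1)}/\epsilon,\\
\langle x,y\rangle\le2H(x)+2H(y)+s^{O(1)}.
\end{gather*}
\end{lemma}
\begin{proof}
Put $\eta=o-\omega/(2g-2)$. Expanding $|x+\eta|^2$ gives
\[ (\omega\cdot x)=\frac{g-1}g|x+\eta|^2+\frac{(\omega\cdot\omega)}{4g(g-1)}. \]
For a second cusp $o_1$ we have $0=|o_1|^2=(\omega\cdot o)+(\omega\cdot o_1)+2(o\cdot o_1)$. By (a), it follows that $(\omega\cdot o)$ and $|\eta|^2$ are at most $s^{O(1)}$. This gives the first bound. The second follows from $2(x\cdot o)=|x|^2-(\omega\cdot x)-(\omega\cdot o)$. The third follows from (a) and $\langle x,y\rangle=(x\cdot o)+(y\cdot o)+(\omega\cdot o)-(x\cdot y)$.
\end{proof}

\subsection{Nef classes}
We prove the following inequality by Bost's method of slopes \cite{Bos}.

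\begin{proposition}\label{P:nef}
Let $X,X'$ be congruence curves of size $s$. Let $a,b>0$ and $T\in\Hom(J,J')_\R$, and suppose that $(T,[C])\le a\,a_C+b\,b_C$ for every irreducible curve $C\subset X\times X'$. Then for all $x\in X(\Qbar)$, $y\in X'(\Qbar)$ and $0<\epsilon\le1/2$,
\[ \langle y,Tx\rangle\le(1+\epsilon)\bigl(aH(x)+bH(y)\bigr)+(a+b)(s/\epsilon)^{O(1)}. \]
\end{proposition}
\begin{proof}
Write $R$ for any quantity bounded by $(a+b)(s/\epsilon)^{O(1)}$. The hypothesis says that $aF+bF'-\cP_T$ is nef, and increasing $a$ and $b$ makes it ample. By continuity and homogeneity, we may assume that $a,b,T$ are integral and $\epsilon$ is rational.

The self-intersection of a nef class is non-negative, so $\|T\|^2\le2ab$. Hence $a|u|^2+b|u'|^2-\langle u',Tu\rangle$ is the canonical height of a symmetric ample bundle on $J\times J'$. Let $\mathcal L$ be its pullback to $X\times X'$, with the canonical metrics, using cusps $o,o'$ as base points. Its class is $2gaF+2g'bF'-\cP_T$. For large and sufficiently divisible $n$, give $V_n=H^0(\mathcal L^n)$ the supremum norms. The arithmetic Hilbert--Samuel theorem \cite[Theorem 1.7]{Zh2} shows that the arithmetic degree of $V_n$ is at least $-o(n^3)$, because $\mathcal L$ is semipositive with non-negative arithmetic self-intersection.

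\emph{A filtration.} Put
\[ i_0=(2g-1-2\epsilon)an,\quad j_0=(2g'-1-2\epsilon)bn,\quad i_1=\epsilon an/g,\quad j_1=\epsilon bn/g', \]
and let $\mathcal M=\mathcal L^n\otimes(\mathcal O(-i_0o)\boxtimes\mathcal O(-j_0o'))$. The $(i,j)$-th Taylor coefficient at $(p,p')$ of a section of a line bundle $\mathcal N$ is a well-defined element of $\mathcal N_{(p,p')}\otimes\omega_p^i\otimes\omega_{p'}^j$, provided that the other coefficients with $i'\le i$ and $j'\le j$ vanish. Consider three lists of functionals of $\sigma\in V_n$, each in lexicographic order:
\begin{enumerate}
\item the coefficients of $\sigma$ at $(o,o')$ in the box $i\le2gan$, $j\le2g'bn$ for which $i<i_0$ or $j<j_0$;
\item the coefficients at $(x,y)$, with $i<i_1$ and $j<j_1$, of $\sigma$ viewed as a section of $\mathcal M$;
\item the remaining coefficients of $\sigma$ at $(o,o')$ in the box.
\end{enumerate}
By considering degrees on fibres, the lexicographically leading exponent of a nonzero section lies in the box, for either ordering of the variables. So the common kernel of (1) is $H^0(\mathcal M)$, each functional is defined on the kernel of its predecessors, and the final kernel is zero.

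Each of the $i_1j_1$ functionals in (2) is nonzero on the kernel of its predecessors. Indeed, subtract from $\mathcal M$ either or both of $i_1(\{x\}\times X')$ and $j_1(X\times\{y\})$. The results are high powers of fixed ample bundles. By Serre vanishing and the Koszul resolution, $H^0(\mathcal M)$ surjects onto the sections over the intersection of these two divisors.

\emph{Norms.} We claim that for each functional the logarithms of its $v$-adic norms sum to at most $nR$. If a section $\tau$ of an admissible bundle on $X$ has zeros $x_1,\dots,x_e$, then
\[ \log\|\tau\|_v=\int\log\|\tau\|_v\,d\mu_v+\sum_i\gamma_v(x_i,\cdot). \]
By (a), dividing out any of the zeros increases the supremum norm by a factor of at most $\exp(eb_v)$. Applying this on the fibres in each direction shows that the passage from $\mathcal L^n$ to $\mathcal M$ costs at most $nR$.

Now work on a product of two discs as in (b). At a finite place, $\mathcal L^n$ and $\mathcal M$ have frames of constant norm there. For $\mathcal O(o)$ this holds because the disc is a formal fibre. For $\mathcal L$ it holds because the bidisc maps into a coset of the kernel of reduction of $J\times J'$, on which a canonical metric is a constant multiple of a model metric. At an infinite place, the curvature of $\mathcal L$ is semipositive with diagonal terms $2ga\mu_v$ and $2g'b\mu'_v$. So $\mathcal L^n$ and $\mathcal M$ have curvature $O(ns(a+b))$ in the disc coordinates. By the local $\partial\bar\partial$-lemma, they have frames with logarithmic norm $O(ns(a+b))$ on the bidisc of half the radius. Cauchy's inequality and (b) now prove the claim.

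\emph{Conclusion.} By Lemma \ref{L:mumford}, the target lines in (1) and (3) have arithmetic degree at most $nR$. A target line in (2) has degree
\[ n\bigl(2gaH(x)+2g'bH(y)-\langle y,Tx\rangle\bigr)-i_0(x\cdot o)-j_0(y\cdot o')+i(\omega\cdot x)+j(\omega\cdot y). \]
By Lemma \ref{L:mumford}, used with $\epsilon/g$ and $\epsilon/g'$, this is at most $n(\Phi+R)$, where
\[ \Phi=(1+8\epsilon)\bigl(aH(x)+bH(y)\bigr)-\langle y,Tx\rangle. \]
The slope inequality bounds the degree of $V_n$, up to $O(n^2\log n)$ with a constant independent of $n$, by the sum of the target degrees and logarithmic norms of the nonzero functionals. Thus
\[ -o(n^3)\le i_1j_1n(\Phi+R)+(2gan+1)(2g'bn+1)nR. \]
Dividing by $i_1j_1n$ and letting $n\to\infty$ gives $\Phi\ge-R$. Finally replace $\epsilon$ by $\epsilon/8$.
\end{proof}

\begin{corollary}\label{C:MD}
Let $X$ be a congruence curve of size $s$, let $z\in X(\Qbar)$ and let $0<\epsilon\le1/2$.
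\begin{enumerate}
\item For $S\in\End(J)_\R$ we have $|\langle z,Sz\rangle-\tr(S)H(z)|\le\|S\|\bigl(\epsilon H(z)+(s/\epsilon)^{O(1)}\bigr)$.
\item Let $\pi\colon X\to X'$ be a finite map to a congruence curve, taking cusps to cusps. Then $|H(\pi z)-\deg(\pi)H(z)|\le\epsilon H(z)+(s/\epsilon)^{O(1)}$.
\item If $z$ is not a cusp, the Weil height of $j(z)$ is at most $s^{O(1)}(1+H(z))$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Define $w$ by $(S,w)=\langle z,Sz\rangle$. By \eqref{E:adj}, every $C\subset X\times X$ has $\|[C]\|\le\sqrt{2g}\,(a_C+b_C)/2$. So Proposition \ref{P:nef} applies to every unit vector $T$, with $a=b=\sqrt{2g}/2$ and $x=y=z$. It gives
\[ \|w\|\le\sqrt{2g}\bigl((1+\epsilon_1)H(z)+(s/\epsilon_1)^{O(1)}\bigr). \]
Since $(1,w)=2gH(z)$, we have $\|w-H(z)\cdot1\|^2=\|w\|^2-2gH(z)^2$. Now take $\epsilon_1=\epsilon^2/100g$.

(2) Apply (1) to $S=\pi^*\pi_*$, with a smaller $\epsilon$. Note that $\deg\pi\le g\le s$.

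(3) By (2) we may pass to a cover and assume $\Lambda\subset\Gamma(2)$. The Legendre function $\lambda$ then has cuspidal divisor $Z_0-Z_\infty$, and equals $1$ at some cusp $o$. So $\log|\lambda(z)|_v=\gamma_v(Z_0-Z_\infty,z)-\gamma_v(Z_0-Z_\infty,o)$. By (a), the height of $\lambda(z)$ is at most $(z\cdot Z_\infty)+(o\cdot Z_0)+2\deg(\lambda)\sum b_v$. Now apply Lemma \ref{L:mumford}.
\end{proof}

\subsection{Orthogonality}
For $x\in X(\Qbar)$ and $y\in X'(\Qbar)$ of positive height, define $w_{x,y}\in\Hom(J,J')_\R$ by
\[ (T,w_{x,y})=\langle y,Tx\rangle\big/\sqrt{H(x)H(y)}\qquad\text{for all }T. \]
The errors in the next statement do not depend on $s$.

\begin{proposition}\label{P:orth}
There is an absolute constant $c_0$ with the following property. Let $X,X'$ be components of $X_U,X_{U'}$ which are congruence curves of size $s$. Let $x\in X(\Qbar)$ and $y\in X'(\Qbar)$ be non-cuspidal non-CM points with $H(x),H(y)\ge s^{c_0}$.
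\begin{enumerate}
\item If $x$ and $y$ are not isogenous, then $\|w_{x,y}\|\le\ell^{O(1)}$.
\item If $(x,y)$ lies on a modular correspondence $C$, then $\bigl\|w_{x,y}-[C]/\sqrt{a_Cb_C}\bigr\|\le\ell^{O(1)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $w=w_{x,y}$. Call an irreducible $C$ which is not a fibre \emph{small} if $a_C<g'/\kappa$, and \emph{large} otherwise. By \eqref{E:adj}, a large $C$ satisfies
\begin{equation}\label{E:large}
\|[C]\|\le2\sqrt{\kappa a_Cb_C}.
\end{equation}
By Lemma \ref{L:rigid}, a small $C$ is modular. Its normalization is a congruence curve of size $s^2$, and its projections $\pi,\pi'$ take cusps to cusps.

Suppose first that $(x,y)=(\pi z,\pi'z)$ lies on a small $C$. Then $\langle y,Tx\rangle=\langle z,Sz\rangle$ for $S=\pi'^*T\pi_*$, and we have $\tr S=(T,[C])$ and $\|S\|=\sqrt{a_Cb_C}\|T\|$. Apply Corollary \ref{C:MD}(1) and (2), with $\epsilon$ a sufficiently high fixed power of $1/s$. For large $c_0$ they give $\|w-[C]/\sqrt{a_Cb_C}\|\le1$.

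Suppose next that $(x,y)$ lies on no small curve. By \eqref{E:large} it suffices to bound $\|w\|$. Put $\varrho=\sqrt{H(y)/H(x)}$. For large $C$, \eqref{E:large} gives
\[ (w,[C])\le\sqrt\kappa\,\|w\|(\varrho a_C+b_C/\varrho). \]
For small $C$, the divisor $C(x)$ consists of $a_C$ points $x'\ne y$. By Corollary \ref{C:MD}(2), each has $H(x')\le2(b_C/a_C)H(x)+s^{O(1)}$. Lemma \ref{L:mumford} then gives
\[ \langle y,[C]x\rangle=\sum_{x'}\langle y,x'\rangle\le5\bigl(a_CH(y)+b_CH(x)\bigr), \]
that is, $(w,[C])\le5(\varrho a_C+b_C/\varrho)$. Fibres have $[C]=0$. So Proposition \ref{P:nef} applies with $T=w$, $a=\tau\varrho$, $b=\tau/\varrho$ and $\epsilon=1/2$, where $\tau=5+\sqrt\kappa\,\|w\|$. It yields
\[ \|w\|^2\le3\tau+\tau s^{O(1)}\bigl(H(x)^{-1}+H(y)^{-1}\bigr)\le4\tau. \]
Hence $\|w\|\le\ell^{O(1)}$.
\end{proof}

\section{Analysis of rational points -- two isogeny classes}\label{S:proof}

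The following lemma prevents cancellation between isogenous conjugates.

\begin{lemma}\label{L:pos}
Let $B$ be a finite group of squarefree integers prime to $\ell$, and let $f$ be a newform as in \eqref{E:ES}. Then $\sum_{M\in B}a_M(f)/\psi(M)\ge(\#B)^{-5}$.
\end{lemma}
\begin{proof}
By the Weil bound, $|a_p(f)|/(p+1)\le2\sqrt2/3<31/32$. Choose independent random signs $\varepsilon_p$ with means $a_p(f)/(p+1)$. The sum equals $\#B$ times the probability that $\prod_{p\mid M}\varepsilon_p=1$ for all $M\in B$. Write $\#B=2^r$, and choose $r$ primes such that the valuations at them identify $B$ with $\F_2^r$. Given the other signs, exactly one choice of signs at these primes works. So the probability is at least $64^{-r}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:key}]
Suppose that $E_1$ and $E_2$ satisfy the hypotheses and are inequivalent. Let $m\ge10$ be minimal with $\ell^{m-4}>\ell^{c_1}d^{14}$, where $c_1$ is an absolute constant chosen below. We choose $A_0$ after $c_1$. Let $f$ be given by Proposition \ref{P:f}, and put $n=\dim A_f\ge\ell^{m-4}$.

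\emph{The divisors.} For large $A_0$, Corollary \ref{C:U} gives groups $U_i\supset\Gamma_{E_i}$ with $\pi_f^{U_i}\ne0$. Put $X_i=X_{U_i^0}$ and $J_i=J_{U_i^0}$. By \eqref{E:ES}, $A_f$ is a factor of the part of $J_i$ fixed by $U_i/U_i^0$. So the components of $X_i$ have genus at least $2$. Each also has at least two cusps, since by Corollary \ref{C:U}(2) every $\mu\in\mathcal X_m$ contributes a weight $2$ Eisenstein series on $X_i$. They are therefore congruence curves of size $s=(\ell d)^{O(1)}$.

Let $\cD_i$ and $B_i$ be given by Lemma \ref{L:D}. The points of $\cD_i$ all have the same height $H_i$, and they have degree at most $2d$. Their sum $D_i$ lies in $J_i(\Q)_\R$. Lombardo's theorem \cite[Theorem 1.1]{Lom} implies that
\[ i_\ell(E/K)\le\bigl(2[K:\Q](1+h(j(E)))\bigr)^{O(1)} \]
for every non-CM $E/K$, where $h$ is the Weil height. Apply this to a point of $\cD_i$. With Lemma \ref{L:index} and Corollary \ref{C:MD}(3), it gives $I(E_i)\le(\ell d(1+H_i))^{O(1)}$. So $H_i\ge s^{c_0}$ for large $A_0$, and Proposition \ref{P:orth} applies to all pairs of points of $\cD_1\sqcup\cD_2$.

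Over $\Qbar$, regard $J_i$ as the product of the Jacobians of the components of $X_i$. Put $w_{ij}=\sum_{x\in\cD_i,\,y\in\cD_j}w_{x,y}\in\Hom(J_i,J_j)_\R$. Each component of $X_i$ contains the same number $r_i\ge1$ of points of $\cD_i$. The restriction of $uT_M$ to a component is a modular correspondence with both degrees equal to $\psi(M)$. Lemma \ref{L:D} and Proposition \ref{P:orth} therefore give
\begin{equation}\label{E:w}
\|w_{12}\|\le\ell^{O(1)}d^2,\qquad\Bigl\|w_{ii}-r_i\sum_{u\in U_i/U_i^0}\ \sum_{M\in B_i}\frac{uT_M}{\psi(M)}\Bigr\|\le\ell^{O(1)}d^2.
\end{equation}
These constants, and those in the rest of the proof, do not depend on $c_1$.

\emph{Projection to $A_f$.} Fix a polarization of $A_f$ over $\Q$. Choose nonzero $\Q$-homomorphisms $\varphi_i\colon A_f\to J_i$ with $u\varphi_i=\varphi_i$ for all $u\in U_i/U_i^0$. The element $\varphi_i^\dagger\varphi_i\in K_f$ is totally positive. After rescaling by $K_f\otimes\R$ we may assume that it is $1$. Let $e_1,\dots,e_n$ be the primitive idempotents of $K_f\otimes\R$, which correspond to the conjugates $f_\nu$ of $f$. For fixed $i$ and $j$, the maps $S_{ij,\nu}=\varphi_je_\nu\varphi_i^\dagger$ are pairwise orthogonal of norm $\sqrt2$. Put
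\[ z_{i,\nu}=e_\nu\varphi_i^\dagger D_i/\sqrt{H_i}\in e_\nu A_f(\Q)_\R,\qquad\text{so that}\quad\langle z_{j,\nu},z_{i,\nu}\rangle=(S_{ij,\nu},w_{ij}). \]

We have $(S_{ii,\nu},uT_M)=2a_M(f_\nu)$. By Lemma \ref{L:pos}, the inner product of $S_{ii,\nu}$ with the main term for $w_{ii}$ in \eqref{E:w} is at least $2d^{-5}$. By Bessel's inequality, it follows that
\[ |z_{1,\nu}|^2\ge d^{-5}\quad\text{and}\quad|z_{2,\nu}|^2\ge d^{-5} \]
for all but $\ell^{O(1)}d^{14}$ values of $\nu$.

On the other hand, $e_\nu A_f(\Q)_\R$ has dimension at most one by Proposition \ref{P:f}(3). Hence
\[ \sum_\nu|z_{1,\nu}|^2|z_{2,\nu}|^2=\sum_\nu\langle z_{2,\nu},z_{1,\nu}\rangle^2\le2\|w_{12}\|^2\le\ell^{O(1)}d^4. \]
Together these give $n\le\ell^{O(1)}d^{14}$. For large $c_1$ this contradicts the choice of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:index} we can choose $A$ so that, for non-CM $E$ over a field $K$ of degree at most $d$,
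\begin{equation}\label{E:A}
i_\ell(E/K)>(\ell d)^A\quad\Longrightarrow\quad I(E)>(\ell d)^{2A_0}.
\end{equation}
Such curves have $\delta(E)\le d$, so they are all equivalent by Proposition \ref{P:key}. Let $E_{\ell,d}$ be one of them, or any curve if there are none.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
(1) Consider the equivalence classes with $I>(\ell\delta)^{2A_0}$. Suppose that two distinct ones have invariants $\delta\le\delta'$. If $\ell\delta'\le(\ell\delta)^2$, then both satisfy the hypotheses of Proposition \ref{P:key} with $d=\delta'$, which is impossible. So $\delta'>\ell\delta^2$. List representatives $E_i$ in order of $\delta_i=\delta(E_i)$, and apply \eqref{E:A} and Lemma \ref{L:index}.

(2) If $N_\ell(d)>(\ell d)^A$, then for some $i$ we have $\delta_i\mid d$ and $(\ell d)^{2A_0}<I(E_i)$. Each $i$ thus accounts for finitely many $d$. For every $i_0$, the upper density of these $d$ is therefore at most $\sum_{i\ge i_0}1/\delta_i$, which tends to $0$. If $d$ is prime, then either $d=\delta_i$ for some $i$, or $d$ is one of the finitely many values coming from a class with $\delta_i=1$.

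(3) Every open subgroup of $\GL_2(\Z_\ell)$ has a normal pro-$\ell$ subgroup of rank at most $4$ and index $O_\ell(1)$. It therefore has at most $(2N)^{O_\ell(1)}$ open subgroups of index at most $N$. Applied to $\GL_2(\Z_\ell)$ itself, this counts the images in the first case of Theorem \ref{T:main}.

In the third case we may conjugate $E$ and assume that it is isogenous to $E_{\ell,d}$. Let $\widetilde\Gamma\subset P\times\Z_\ell^\times$ be the image of the group $W$ of $E_{\ell,d}$ under its projective action and the cyclotomic character. Let $\widehat\Gamma\subset\GL_2(\Q_\ell)$ be the preimage of $\widetilde\Gamma$ under $g\mapsto(\bar g,\det g)$, a map with kernel $\{\pm1\}$. Then $\widehat\Gamma$ is compact and open, so it is conjugate to an open subgroup of $\GL_2(\Z_\ell)$. The image $\rho_{E,\ell^\infty}(G_K)$ is conjugate to a subgroup of $\widehat\Gamma$ of index at most $2d$, and the same count applies.
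\end{proof}

\begin{thebibliography}{BBHJM}
\bibitem[Abr]{Abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), 1005--1011.
\bibitem[Ara]{Ara} K. Arai, \emph{On uniform lower bound of the Galois images associated to elliptic curves}, J. Th\'eor. Nombres Bordeaux 20 (2008).
\bibitem[BBHJM]{BBHJM} J. Balakrishnan, L. A. Betts, D. Hast, A. Jha and J. S. M\"uller, \emph{Rational points on the non-split Cartan modular curve of level 27 and quadratic Chabauty over number fields}, preprint (2025).
\bibitem[Bos]{Bos} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).
\bibitem[CT]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. 162 (2013).
\bibitem[Car]{Car} H. Carayol, \emph{Sur les repr\'esentations galoisiennes modulo $\ell$ attach\'ees aux formes modulaires}, Duke Math. J. 59 (1989).
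\bibitem[DLM]{DLM} V. Dose, G. Lido and P. Mercuri, \emph{Automorphisms of Cartan modular curves of prime and composite level}, Algebra Number Theory 16 (2022).
\bibitem[Elk]{Elk} N. Elkies, \emph{On elliptic $K$-curves}, in Modular curves and abelian varieties, Progr. Math. 224 (2004).
\bibitem[HP]{HP} P. Habegger and J. Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. 148 (2012).
\bibitem[Jav]{Jav} A. Javanpeykar, \emph{Polynomial bounds for Arakelov invariants of Belyi curves}, with an appendix by P. Bruin, Algebra Number Theory 8 (2014).
\bibitem[Kam]{Kam} S. Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. 109 (1992).
\bibitem[Lom]{Lom} D. Lombardo, \emph{Bounds for Serre's open image theorem for elliptic curves over number fields}, Algebra Number Theory 9 (2015).
\bibitem[Man]{Man} Yu. Manin, \emph{The $p$-torsion of elliptic curves is uniformly bounded}, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969).
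\bibitem[Mum]{Mum} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. 87 (1965).
\bibitem[Ngu]{Ngu} T. Nguyen Xuan, \emph{Complete classification of $7$-adic Galois images for non-CM elliptic curves over $\Q$}, arXiv:2609.35460.
\bibitem[Rib]{Rib} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, in Lecture Notes in Math. 601 (1977).
\bibitem[RSZB]{RSZB} J. Rouse, A. Sutherland and D. Zureick-Brown, \emph{$\ell$-adic images of Galois for elliptic curves over $\Q$}, Forum Math. Sigma 10 (2022).
\bibitem[RZB]{RZB} J. Rouse and D. Zureick-Brown, \emph{Elliptic curves over $\Q$ and $2$-adic images of Galois}, Res. Number Theory 1 (2015).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).
\bibitem[Tur]{Tur} G. Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.
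\bibitem[Voj]{Voj} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).
\bibitem[YYZ]{YYZ} J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, preprint (2026).
\bibitem[Yua]{Yua} X. Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.
\bibitem[Zh1]{Zh1} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).
\bibitem[Zh2]{Zh2} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
\end{thebibliography}
\end{document}
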